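# Affine Deligne–Lusztig varieties are Cohen–Macaulay up to perfection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartl and Viehmann proved that basic affine Deligne–Lusztig varieties in the affine Grassmannian are equidimensional. This is now known for all $\sigma$-conjugacy classes and all local fields. We prove that, as perfect schemes, the varieties $X_\mu(b)$ are Cohen–Macaulay and that their shifted constant sheaves are perverse. The closed varieties $X_{\le\mu}(b)$ are Cohen–Macaulay in equal characteristic, and are locally connected in codimension one over every local field. These results follow from a depth bound valid for all reductive groups and parahoric levels. An example for $\mathrm{GL}_3$ shows that passing to the perfection is necessary.

## 1. Introduction

Let $F$ be a non-archimedean local field with uniformizer $\pi$ and residue field $\mathbb F_q$ of characteristic $p$. Put $k=\overline{\mathbb F}_q$. Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$.

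Let $G$ be a connected reductive group over $F$, and let $\rho$ be the half-sum of the positive roots. For $b\in G(\breve F)$, write $[b]$ for its $\sigma$-conjugacy class, $\nu_b$ for its dominant Newton point, and $J_b$ for its $\sigma$-centralizer. Put $\operatorname{def}(b)=\operatorname{rk}_FG-\operatorname{rk}_FJ_b$.

For $G$ unramified, $K$ hyperspecial and $\mu$ a dominant coweight, put
$$X_\mu(b)=\{gK: g^{-1}b\sigma(g)\in K\pi^\mu K\},\qquad X_{\le\mu}(b)=\bigcup_{\mu'\le\mu}X_{\mu'}(b),$$
$$d(\mu,b)=\langle\rho,\mu-\nu_b\rangle-\tfrac12\operatorname{def}(b).$$

### Previous results

When nonempty, these varieties have dimension $d(\mu,b)$ [GHKR, Vi1, Ham1, Zh1]. Hartl and Viehmann [HV1, Theorem 1.2] proved that they are equidimensional if $\operatorname{char}F=p$, $G$ is split and $b$ is basic. This was extended to all $b$ in [HV2], to unramified groups in [VWu, HamV1], and to mixed characteristic by Takaya [Ta]. Equidimensionality results at other levels are in [Ham2, MV, SV].

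To my knowledge, equidimensionality is the strongest general statement known about the local rings of these varieties. More is known in cases with an explicit description. For example, Vollaard and Wedhorn [VoW] proved that the supersingular locus for $\mathrm{GU}(1,n-1)$ at an inert prime is a local complete intersection.

### New results

We regard affine Deligne–Lusztig varieties as perfect schemes. A *perfect variety* is the perfection of a separated $k$-scheme of finite type, called a *model*.

Let $(R,\mathfrak m)$ be a local ring in which $\mathfrak m$ is the radical of a finitely generated ideal. Define $H^i_{\mathfrak m}(R)$ by the Čech complex, and put
$$\operatorname{depth}R=\inf\{i:H^i_{\mathfrak m}(R)\neq0\}.$$

Let $X$ be locally a perfect variety. For $x\in X$, let $\delta(x)=\dim\overline{\{x\}}$, and let $U_x$ be the punctured spectrum of the strict henselization $\mathcal O^{sh}_{X,x}$.

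- $X$ is *Cohen–Macaulay* if $\operatorname{depth}\mathcal O_{X,x}\ge\dim\mathcal O_{X,x}$ for all $x$. On a model, this says that every local cohomology class below the top degree is killed by a power of Frobenius. See [BBLSZ, CL] for this notion.
- $X$ is *locally connected in codimension one* if $U_x$ is connected whenever $\dim\mathcal O_{X,x}\ge2$.

Two planes meeting in a point are equidimensional, but their perfection has neither property.

**Theorem A.** *Let $G$ be unramified and $K$ hyperspecial. Let $\mu$ and $b$ be arbitrary with $X_{\le\mu}(b)\ne\emptyset$, and put $d=d(\mu,b)$.*

1. *If $\operatorname{char}F=p$, then $X_{\le\mu}(b)$ is Cohen–Macaulay of pure dimension $d$.*
2. *For every $F$, the variety $X_\mu(b)$ is Cohen–Macaulay of pure dimension $d$, and $\mathbb F_\ell[d]$ is a perverse sheaf on it for every prime $\ell\ne p$.*
3. *For every $F$, the variety $X_{\le\mu}(b)$ has pure dimension $d$ and is locally connected in codimension one. Any two irreducible components in the same connected component are joined by a chain of irreducible components whose consecutive intersections have dimension $d-1$.*

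Everything here except the pure dimension is new. The proof does not use the earlier equidimensionality theorems.

Theorem A follows from a general estimate. Let $G$ be arbitrary, and let $K\subset LG$ be the positive loop group of a parahoric model over $\mathcal O_F$. Let $S\subset LG/K$ be a locally closed finite union of $K$-orbits, of pure dimension. Let $Y\subset LG$ be its preimage, and put
$$X=X_S(b)=\{gK:g^{-1}b\sigma(g)\in Y\}.$$
Assume $X\neq\emptyset$. Let $c$ be the largest length of a chain $[b]=\beta_0<\dots<\beta_c$ of $\sigma$-conjugacy classes meeting $Y$, in the usual partial order. Put
$$e=\dim S-\langle2\rho,\nu_b\rangle-c .$$

**Theorem B.**

1. *Every irreducible component of $X$ has dimension at least $e$.*
2. *If $S$ is Cohen–Macaulay, then $\operatorname{depth}\mathcal O_{X,x}\ge e-\delta(x)$ for all $x\in X$.*
3. *If $S$ is open in a Schubert variety, then $U_x$ is connected whenever $\delta(x)\le e-2$.*
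4. *If $S$ is perfectly smooth, then $\mathbb F_\ell[e]\in{}^pD^{\ge0}(X)$ for every prime $\ell\neq p$.*

Part (1) is the familiar consequence of purity; compare [HV1, SV]. Parts (2)–(4) are new.

**Corollary C.** *Let $G$ be quasi-split, possibly ramified, over any $F$. Parts (2) and (3) of Theorem A hold at very special level. At Iwahori level, if $w$ is cordial in the sense of [MV], then every nonempty $X_w(b)$ is equidimensional, Cohen–Macaulay and locally connected in codimension one, and $\mathbb F_\ell[\dim X_w(b)]$ is perverse on it.*

Section 7 gives the analogous statement for closed Newton strata of Siegel modular varieties. Section 8 proves that the perfection cannot be omitted.

**Proposition D.** *Let $F=\mathbb F_q((\pi))$ with $q\ge7$, and let $G=\mathrm{GL}_3$. With its usual reduced structure, locally of finite type over $k$, the surface $X_{\le(1,0,-1)}(1)$ is not Cohen–Macaulay.*

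One case remains conditional. If $\operatorname{char}F=0$ and $\mu$ is not minuscule, we obtain that the closed variety $X_{\le\mu}(b)$ is Cohen–Macaulay provided that the Witt vector Schubert variety is. That is known for sufficiently small $\mu$ [CL], and I do not prove it in general.

### Method

Purity of the Newton stratification says that Newton strata are affine over the base. The proofs of equidimensionality extract from this a bound on codimension. We extract a bound on cohomological dimension, which Frobenius turns into a bound on depth.

To transfer this bound to $X$, we compare strict henselizations on infinite-dimensional covers. This replaces [HV1, Theorem 1.1] and the correspondences of [HV2, Ta]. Those correspondences control dimension but not depth.

## 2. Quoted results

In Sections 2, 4, 5 and 6, schemes are perfect unless they are called models. Fix a $\sigma$-stable Iwahori subgroup $I\subset K$, and let $K_n\subset K$ be the congruence subgroups. A *smooth torsor* means an étale-locally trivial torsor under the perfection of a connected smooth affine $k$-group.

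Put $J=J_b(F)$, and define
$$\lambda:LG\to LG,\qquad \lambda(g)=g^{-1}b\sigma(g).$$

**(F1) Representability** [PR, Zh1, BS], [HamV2, Lemma 1.1]. The loop group $LG$ is an increasing union of closed affine subschemes. The quotient $LG/K$ is an increasing union of projective perfect varieties, and $LG\to LG/K$ has sections étale-locally. Each $X_S(b)$ is a scheme, and is locally a perfect variety.

**(F2) Semicontinuity** [RR, Theorem 3.6], [HV1, Theorem 7.3]; in this generality [Zh2, Theorem 3.32]. For each class $\beta$, the set $Y^{\le\beta}=\{y\in Y:[y]\le\beta\}$ is closed and constructible. Hence the Newton strata $Y^\beta$ are quasi-compact and locally closed, and only finitely many are nonempty.

**(F3) Local constancy** [FS, Theorem I.2.1], due in general to Hamacher and Kim. The stratum of $[b]$ in the v-stack of $G$-isocrystals is the classifying stack of the locally profinite group $J$. In particular, $\lambda^{-1}(Y)\to Y^{[b]}$ is a $\underline J$-torsor for the v-topology.

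**(F4) Straight elements** [He1, Theorem 3.7 and Proposition 4.5]; see also [He3] and [Zh2, §3] for general $F$ and $G$. Every class $[b]$ contains a representative of an element $\tau$ of the Iwahori–Weyl group such that $\ell(\tau)=\langle2\rho,\nu_b\rangle$ and $I(k)$ acts transitively on $(I\tau I)(k)$ by $\sigma$-conjugation.

**(F5) Numerical results.** Let $G$ be quasi-split.

- (a) Every chain from $[b]$ to $[b']$ has length at most $\langle\rho,\nu_{b'}-\nu_b\rangle+\frac12(\operatorname{def}b-\operatorname{def}b')$. See [Ch, Ko] and [Vi2, Theorem 3.4], as combined in [MV, §3].
- (b) At very special level, in particular at hyperspecial level, $\dim K\pi^\mu K/K=\langle2\rho,\mu\rangle$. If $X_\mu(b)\ne\emptyset$, then $[b]\le[\pi^\mu]$ [RR, He2] and $\dim X_\mu(b)=d(\mu,b)$ [GHKR, Vi1, Ham1, Zh1], [He3, Theorem 2.29].
- (c) At Iwahori level, $\dim X_w(b)\le\frac12\big(\ell(w)+\ell(\eta(w))-\operatorname{def}b-\langle2\rho,\nu_b\rangle\big)$ [He3, Theorem 2.30]. Here $\eta$ is He's map to the finite Weyl group.

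Let $[b_w]$ be the generic class in $IwI$. By definition, $w$ is *cordial* if $\ell(w)-\ell(\eta(w))=\langle2\rho,\nu_{b_w}\rangle-\operatorname{def}b_w$.

**(F6) Schubert varieties** [Fa, Theorem 8], [PR, Theorem 8.4]. If $\operatorname{char}F=p$ and $G$ is unramified, Schubert varieties have Cohen–Macaulay models. One uses the Schubert varieties of the simply connected group, which have the same perfections [HLR].

We also need the following known fact.

**Lemma 2.1.** *Schubert varieties are geometrically unibranch, for every $F$.*

*Proof.* Pulling back along $LG/I\to LG/K$, we may assume $K=I$. Let $w=sv>v$ with $s$ simple, let $P_s$ be the corresponding parahoric, and write $S_v,S_w$ for the Schubert varieties.

Fix a geometric point $x$ of $S_w$. As $g$ runs through the projective line $P_s/I$, the Bruhat cell of $g^{-1}x$ takes two values $u<su$, the smaller one at exactly one point. So each geometric fibre of $P_s\times^IS_v\to S_w$ is a point or a projective line.

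By induction, the Demazure resolution of $S_w$ has geometrically connected fibres. Its source is normal, so it factors surjectively through the normalization of $S_w$. The geometric fibres of the normalization are therefore single points. ∎

## 3. Local algebra

The first lemma is a local form of the bound of Roth and Vakil [RV].

**Lemma 3.1.** *Let $A$ be noetherian, and let $V(\mathfrak a)=T_0\subset\dots\subset T_c=\operatorname{Spec}A$ be closed subsets. Suppose each $T_i\setminus T_{i-1}$ is affine with its reduced structure. Then $H^j_{\mathfrak a}(M)=0$ for all $j>c$ and all $A$-modules $M$.*

*Proof.* First let $M$ be supported on $T_i$. It is a filtered union of modules on infinitesimal thickenings of $T_i$, and the thickenings of $T_i\setminus T_{i-1}$ are affine. Hence
$$H^j_{T_{i-1}}(M)=H^{j-1}(\operatorname{Spec}A\setminus T_{i-1},\widetilde M)=0\qquad(j\ge2).$$
For general $M$, use $R\Gamma_{T_{i-1}}=R\Gamma_{T_{i-1}}\circ R\Gamma_{T_i}$. By descending induction, $R\Gamma_{T_i}(M)$ lies in degrees $\le c-i$. ∎

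For regular $A$, part (b) of the next proposition is due to Lyubeznik [Ly], following ideas of Peskine and Szpiro [PS]. We need it for singular $A$. Part (c) is a form of Grothendieck's connectedness theorem, with the proof of Brodmann and Rung [BR].

**Proposition 3.2.** *Let $(A,\mathfrak m)$ be a noetherian local $\mathbb F_p$-algebra, and let $\mathfrak a\subset\mathfrak m$ be an ideal. Suppose $H^j_{\mathfrak a}(M)=0$ for all $j>c$ and all $M$.*

- (a) *If $\mathfrak a$ is $\mathfrak m$-primary, then $\dim A\le c$.*
- (b) *If $\operatorname{depth}A_{\rm perf}\ge r$, then $\operatorname{depth}(A/\mathfrak a)_{\rm perf}\ge r-c$.*
- (c) *If $A$ is excellent and normal with $\dim A\ge c+2$, then the punctured spectrum of $(A/\mathfrak a)^{sh}$ is nonempty and connected.*

*Proof.* (a) This follows from $H^{\dim A}_{\mathfrak m}(A)\ne0$.

(b) Put $B=A_{\rm perf}$, $\bar B=(A/\mathfrak a)_{\rm perf}$ and $E=\tau^{\ge r}R\Gamma_{\mathfrak m}(A)$. Since $R\Gamma_{\mathfrak m}(B)$ lies in degrees $\ge r$, the map $R\Gamma_{\mathfrak m}(A)\to R\Gamma_{\mathfrak m}(B)$ factors through $E$. Therefore the natural map $u_n:R\Gamma_{\mathfrak m}(A/\mathfrak a^n)\to R\Gamma_{\mathfrak m}(\bar B)$ factors as
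$$R\Gamma_{\mathfrak m}(A)\otimes^LA/\mathfrak a^n\to E\otimes^LA/\mathfrak a^n\xrightarrow{\,v_n\,}E\otimes^LA/\mathfrak a\to R\Gamma_{\mathfrak m}(B)\otimes^LA/\mathfrak a\to R\Gamma_{\mathfrak m}(\bar B).$$

Fix $i<r-c$. Let $D$ be the Matlis dual of $E$. Its cohomology is bounded, lies in degrees $\le-r$, and is finitely generated over $\widehat A$. The Matlis dual of $H^i(v_n)$ is
$$\operatorname{Ext}^{-i}_A(A/\mathfrak a,D)\longrightarrow\operatorname{Ext}^{-i}_A(A/\mathfrak a^n,D).$$
The colimit of the targets is $H^{-i}_{\mathfrak a}(D)$, which vanishes because $-i>c-r$. The source is finitely generated over $\widehat A$, so the map is zero for large $n$. Thus $H^i(u_n)=0$ for some $n$.

Choose $s$ with $p^s\ge n$. Then $a\mapsto a^{p^s}$ defines a ring homomorphism $f:A/\mathfrak a\to A/\mathfrak a^n$. On local cohomology we have
$$\mathrm{Frob}^s\circ H^i(u_1)=H^i(u_n)\circ f_*=0.$$
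Frobenius is bijective on $H^i_{\mathfrak m}(\bar B)$, so $H^i(u_1)=0$. Every class in $H^i_{\mathfrak m}(\bar B)$ is carried into the image of $H^i(u_1)$ by some power of Frobenius. Hence $H^i_{\mathfrak m}(\bar B)=0$.

(c) The completion $A'$ of $A^{sh}$ is a normal local domain of dimension $m=\dim A$. We have $H^j_{\mathfrak a}(A')=0$ for $j\ge m-1$. In particular, $\mathfrak aA'$ is not primary to the maximal ideal.

Suppose $V(\mathfrak aA')=V(\mathfrak b)\cup V(\mathfrak c)$, where both sets have positive dimension and they meet only in the closed point. The Mayer–Vietoris sequence contains
$$H^{m-1}_{\mathfrak a}(A')\to H^m_{\mathfrak m}(A')\to H^m_{\mathfrak b}(A')\oplus H^m_{\mathfrak c}(A').$$
The left term is zero, and the right term is zero by the Hartshorne–Lichtenbaum theorem. The middle term is nonzero, a contradiction. So the punctured spectrum of $A'/\mathfrak aA'$ is connected. It surjects onto that of $(A/\mathfrak a)^{sh}$. ∎

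**Lemma 3.3.** *A smooth torsor over a Cohen–Macaulay perfect variety is Cohen–Macaulay.*

*Proof.* By flat base change the property is étale-local, so we may assume that the torsor is a product. Each of its local rings is then a filtered colimit of rings $A_{\rm perf}\otimes_AA'$. Here $A$ is a local ring of a model of the base, and $A\to A'$ is local and essentially smooth, with closed fibre of a fixed dimension $m$.

Lift a regular system of parameters of that fibre to $t_1,\dots,t_m\in A'$. Then $R\Gamma_{(t)}(A')=M[-m]$, where $M=\varinjlim_n A'/(t_1^n,\dots,t_m^n)$ is flat over $A$. Hence
$$H^i_{\mathfrak m'}(A_{\rm perf}\otimes_AA')=H^{i-m}_{\mathfrak m}(A_{\rm perf})\otimes_AM,$$
which vanishes for $i<\dim A+m$. ∎

Write $H^i_{\bar x}(\mathbb F_\ell)$ for the étale cohomology of $\operatorname{Spec}\mathcal O^{sh}_{X,x}$ with supports in the closed point. Then $U_x$ is nonempty and connected if and only if these groups vanish for $i\le1$. Also, $\mathbb F_\ell[e]\in{}^pD^{\ge0}(X)$ means that they vanish for all $x$ and all $i<e-\delta(x)$.

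**Lemma 3.4.** *Let $T=\varprojlim T_n$, where each $T_n$ is locally a perfect variety and the transition maps are smooth torsors. Let $t\in T$ have images $t_n$.*

- (a) *If $\dim\mathcal O_{T,t}<\infty$, then for all large $n$ the point $t$ is the generic point of the fibre over $t_n$.*
- (b) *If $t$ is the generic point of the fibre over $t_n$, then $R=\mathcal O^{sh}_{T_n,t_n}$ and $R'=\mathcal O^{sh}_{T,t}$ have the same dimension and the same depth. Moreover, $H^i_{\bar t_n}(\mathbb F_\ell)\cong H^i_{\bar t}(\mathbb F_\ell)$ for all $i$.*

*Proof.* The difference $\dim\mathcal O_{t_{n+1}}-\dim\mathcal O_{t_n}$ is the codimension of $t_{n+1}$ in its fibre. By going down, $\dim\mathcal O_{t_n}\le\dim\mathcal O_t$. So under the hypothesis of (a) the differences are eventually zero, which proves (a).

In (b), the differences vanish from level $n$ on. Every finite chain of primes in $\mathcal O_t$ stays strict at some finite level, and strict henselization preserves dimension. So $\dim R=\dim R'$.

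The map $R\to R'$ is faithfully flat, and only the closed point lies over the closed point. Hence $H^i_{\mathfrak m'}(R')=H^i_{\mathfrak m}(R)\otimes_RR'$, and the depths agree.

Finally, the punctured spectrum of $R'$ is the preimage of that of $R$. The last assertion follows from smooth base change for the inclusion of the punctured spectrum, followed by passage to the limit. Perfection does not affect étale cohomology. ∎

Depth is also unchanged by strict henselization, again by flat base change.

## 4. The torsor over a Newton stratum

We use the notation of Theorem B. Put $N=Y^{[b]}$ and $P=\lambda^{-1}(Y)$. As in [HamV1, Ham2], consider
$$X\longleftarrow P\xrightarrow{\ \lambda\ }N .$$
The left map is a $K$-torsor, so $P$ is a scheme.

Part (a) below is the purity theorem [dJO, Va, HV1, Zh2]. We include its short deduction from (F3), because (b) uses the same argument.

**Lemma 4.1.**

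- (a) *The inclusion $N\to Y$ is affine.*
- (b) *The map $\lambda:P\to N$ induces isomorphisms on strict henselizations. In particular, it is flat.*

*Proof.* Since $N$ is quasi-compact, (F3) gives a v-cover $N'\to N$ with $N'$ affine and $P\times_NN'\cong\underline J\times N'$.

Write $LG=\bigcup B_m$ as in (F1), and put $P_m=P\cap B_m$. Each $P_m$ is closed in $P$ and affine over $Y$, hence affine over $N$. Its base change to $N'$ is a quasi-compact closed subscheme of $\underline J\times N'$, so it is integral over $N'$. Since v-covers are universally submersive, $P_m\to N$ is universally closed. Being affine, it is integral.

(a) For large $m$, a section $N'\to P$ lands in $P_m$, so $P_m\to N$ is surjective. For an affine open $V\subset Y$, the scheme $V\cap N$ thus receives an integral surjection from an affine scheme. It is affine by Chevalley's theorem [St, Tag 05YU].

(b) Let $A$ be a strict henselization of $N$ at a point, and put $P_A=P\times_N\operatorname{Spec}A$. Let $u\in P_A$ lie over the closed point, and put $Q=\operatorname{Spec}\mathcal O_{P_A,u}$. As $P_A\to P$ is pro-étale, it suffices to prove that $Q\to\operatorname{Spec}A$ is an isomorphism.

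A quasi-compact open neighbourhood $V$ of $u$ lies in some $P_{m,A}=\operatorname{Spec}B$. The ring $B$ is a union of finite $A$-algebras, and each of these is a product of local rings because $A$ is henselian. So $Q$ is a filtered intersection of open and closed subsets $Q_\alpha$ of $\operatorname{Spec}B$.

By quasi-compactness we may assume $Q_\alpha\subset V$. Then each $Q_\alpha$ is open and closed in $P_A$. It follows that $Q$ is a connected component of $P_A$, and that it is integral over $A$.

The image of $Q_\alpha$ in $\operatorname{Spec}A$ is closed, by integrality. It is also open: this can be checked after pullback to $N'$, and $\underline J\times N'\to N'$ is universally open. So each $Q_\alpha$ surjects onto $\operatorname{Spec}A$. The fibres are quasi-compact, so $Q$ surjects as well.

Two geometric points of $Q$ over the same geometric point of $\operatorname{Spec}A$ differ by some $j\in J$. Then $jQ=Q$, so $j$ fixes $u$. The residue field of $A$ is algebraically closed, and hence equals that of $u$. Since $J$ acts freely on geometric points, $j=1$.

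Thus $Q\to\operatorname{Spec}A$ is integral, surjective and radicial. A universal homeomorphism of perfect schemes is an isomorphism [BS, Lemma 3.8]. ∎

## 5. Comparison of local rings

Call a subset $A\subset LG$ *admissible* if it is bounded and is the preimage of a constructible subset of $LG/K_n$ for some $n$. Put
$$\operatorname{vdim}A=\dim(A/K_n)-\dim(K/K_n).$$

Left translation by $g\in G(\breve F)$ clearly preserves $\operatorname{vdim}$. So does right translation. Indeed, if $K_m\subset g^{-1}K_ng$, then all fibres of $Ag/K_m\to A/K_n$ are isomorphic to $g^{-1}K_ng/K_m$. Hence $\operatorname{vdim}(Ag)-\operatorname{vdim}A$ does not depend on $A$. For $A=I$ and $g\in IwI$, it equals $\operatorname{vdim}(g^{-1}Ig)-\operatorname{vdim}I=\ell(w)-\ell(w^{-1})=0$.

The next lemma is a version for closed subsets of [He3, Theorem 2.23]; compare [MV, SV].

**Lemma 5.1.** *Let $C\subset N$ be closed, irreducible, admissible and stable under $\sigma$-conjugation by $K$. Then*
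$$\dim\big(\lambda^{-1}(C)/K\big)=\operatorname{vdim}C-\langle2\rho,\nu_b\rangle .$$

*Proof.* We use the following counting principle. Let a connected algebraic group $H$ act on a variety, and let $A$ be a nonempty constructible subset. Suppose that $\{h:hy\in A\}$ has codimension $r$ in $H$ for every geometric point $y$ of $HA$. Then $\dim HA=\dim A+r$, because $\{(h,y):hy\in A\}\cong H\times A$. This applies to $\sigma$-conjugation by $I$ on admissible sets, by letting $I/K_m$ act modulo $K_n$ for $m\gg n\gg0$.

We may assume that $b$ represents an element $\tau$ as in (F4). Put $O=I\tau I$ and $X'=\lambda^{-1}(C)/I$. For a representative $v$ of an element of the Iwahori–Weyl group, put
$$X'_v=X'\cap IvI/I,\qquad A_v=O\cap vC\sigma(v)^{-1},\qquad A_v'=v^{-1}A_v\sigma(v).$$
Let $C_v\subset C$ be the admissible set of all $I$-$\sigma$-conjugates of points of $A'_v$. These four sets are all empty or all nonempty. Assume that they are nonempty.

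The group $I$ is transitive on $O$, and $i^{-1}b\sigma(i)\in A_v$ if and only if $ivI\in X'_v$. The principle gives
$$\operatorname{vdim}O=\operatorname{vdim}A_v+\ell(v)-\dim X'_v. \tag{1}$$

By (F4), the $k$-points of $\{hI:h^{-1}b\sigma(h)\in O\}$ form the set $J/(J\cap I)$. So this locus is finite in every bounded subvariety. By translation, the same holds with $b$ replaced by any geometric point $y$ of $C$.

For such $y$, we have $i^{-1}y\sigma(i)\in A'_v$ if and only if $h=iv^{-1}$ satisfies $h^{-1}y\sigma(h)\in O$. For $y\in C_v$, these $i$ therefore form finitely many cosets of $I\cap v^{-1}Iv$, which has codimension $\ell(v)$. The principle gives
$$\operatorname{vdim}C_v=\operatorname{vdim}A'_v+\ell(v). \tag{2}$$

Since $\operatorname{vdim}A_v=\operatorname{vdim}A'_v$, equations (1) and (2) give $\dim X'_v=\operatorname{vdim}C_v-\operatorname{vdim}O$. The geometric generic point of $C$ is $\sigma$-conjugate to $b$, so it lies in some $C_v$. Taking the supremum over $v$, we get
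$$\dim X'=\operatorname{vdim}C-\ell(\tau)-\operatorname{vdim}I.$$
The fibres of $X'\to\lambda^{-1}(C)/K$ have dimension $\dim K/I=-\operatorname{vdim}I$, and the lemma follows. ∎

Put $Y_n=Y/K_n$. This is a smooth torsor over $S$. By (F2), for large $n$ every $Y^{\le\beta}$ is the preimage of a closed subset of $Y_n$. We consider only such $n$, write $Y_n^\beta$ for the resulting strata, and put $N_n=Y_n^{[b]}$.

**Proposition 5.2.** *For every $x\in X$ there are an integer $n$ and a point $z\in N_n$ with the following properties.*

- (a) *The rings $\mathcal O_{X,x}$ and $\mathcal O_{N_n,z}$ have the same dimension and the same depth.*
- (b) *The groups $H^i_{\bar x}(\mathbb F_\ell)$ for $X$ and $H^i_{\bar z}(\mathbb F_\ell)$ for $N_n$ are isomorphic.*
- (c) $\dim\mathcal O_{Y_n,z}=\dim S-\langle2\rho,\nu_b\rangle-\delta(x)$.

*Proof.* Let $\tilde x\in P$ be the generic point of the fibre over $x$, and put $y=\lambda(\tilde x)$. Lemma 3.4(b) applies to $P=\varprojlim P/K_n$ and compares $x$ with $\tilde x$.

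By Lemma 4.1(b), $\mathcal O^{sh}_{P,\tilde x}\cong\mathcal O^{sh}_{N,y}$. In particular, $\mathcal O_{N,y}$ has finite dimension. By Lemma 3.4(a), for large $n$ the point $y$ is the generic point of the fibre over its image $z\in N_n$. A second application of Lemma 3.4(b) proves (a) and (b).

Let $C$ be the closure of $y$ in $N$. It is the preimage of $\overline{\{z\}}$, so it is admissible and
$$\operatorname{vdim}C=\delta(z)-\dim K/K_n.$$
The closure of $\tilde x$ in $P$ is the preimage of $\overline{\{x\}}$, so it is $K$-stable. Hence $C$ is stable under $\sigma$-conjugation by $K$.

As $\lambda$ is flat, every point of $\lambda^{-1}(C)$ is a specialization of a point of $\lambda^{-1}(y)=J\tilde x$. Thus $\lambda^{-1}(C)/K=\bigcup_{j\in J}j\overline{\{x\}}$, which has dimension $\delta(x)$. Lemma 5.1 gives
$$\delta(z)=\delta(x)+\langle2\rho,\nu_b\rangle+\dim K/K_n.$$
Since $Y_n$ has pure dimension $\dim S+\dim K/K_n$, this proves (c). ∎

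## 6. Proofs of the main results

### Proof of Theorem B

Fix $x\in X$, and choose $n$ and $z$ as in Proposition 5.2.

For a class $\beta\ge[b]$ meeting $Y$, let $h(\beta)$ be the largest length of a chain from $[b]$ to $\beta$ consisting of classes that meet $Y$. Put
$$T_i=\bigcup_{\beta\ge[b],\ h(\beta)\le i}Y_n^\beta\qquad(0\le i\le c).$$
By (F2), $T_c$ is open in $Y_n$ and each $T_i$ is closed in $T_c$. Also $T_0=N_n$.

The classes with $h(\beta)=i$ are pairwise incomparable. So their strata are open and closed in $T_i\setminus T_{i-1}$. Each inclusion $Y_n^\beta\to Y_n$ is affine, by Lemma 4.1(a) for $\beta$ and faithfully flat descent. Therefore
$$T_i\setminus T_{i-1}\hookrightarrow T_i\quad\text{is an affine open immersion.} \tag{3}$$

Choose a reduced affine model of a neighbourhood of $z$ in $T_c$. Let $A$ be its local ring at $z$, and let $\mathfrak a$ be the ideal of $T_0$. Affineness is insensitive to perfection [BS, Lemma 3.4]. So (3) and Lemma 3.1 show that $(A,\mathfrak a)$ satisfies the hypothesis of Proposition 3.2. We have $(A/\mathfrak a)_{\rm perf}=\mathcal O_{N_n,z}$, and Proposition 5.2(c) reads
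$$\dim A-c=e-\delta(x). \tag{4}$$

(1) Let $x$ be the generic point of an irreducible component. By Proposition 5.2(a), $A/\mathfrak a$ has dimension zero. Proposition 3.2(a) and (4) give $\delta(x)\ge e$.

(2) By Lemma 3.3, $\operatorname{depth}A_{\rm perf}\ge\dim A$. Propositions 5.2(a) and 3.2(b) give
$$\operatorname{depth}\mathcal O_{X,x}=\operatorname{depth}(A/\mathfrak a)_{\rm perf}\ge\dim A-c=e-\delta(x).$$

(3) By Lemma 2.1, $S$ is geometrically unibranch, and hence so is $Y_n$. The normalization of our model is then another model, so we may assume that $A$ is normal. If $\delta(x)\le e-2$, then $\dim A\ge c+2$ by (4). Now apply Propositions 3.2(c) and 5.2(b).

(4) Let $j$ be the open immersion (3), and let $\iota:T_{i-1}\to T_i$ be its complement. The functor $j_!$ is perverse $t$-exact because $j$ is affine [BBD, 4.1.3]. Consider the triangle
$$\mathbb F_\ell\to\iota_*\mathbb F_\ell\to j_!\mathbb F_\ell[1].$$
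It shows that $\mathbb F_\ell\in{}^pD^{\ge r}(T_i)$ implies $\mathbb F_\ell\in{}^pD^{\ge r-1}(T_{i-1})$.

Since $T_c$ is perfectly smooth, we may start with $r=\dim Y_n$. After $c$ steps we find that the groups $H^i_{\bar z}(\mathbb F_\ell)$ for $N_n$ vanish for
$$i<\dim Y_n-c-\delta(z)=\dim A-c=e-\delta(x).$$
Proposition 5.2(b) finishes the proof. ∎

### Proof of Theorem A and Corollary C

Suppose that $\dim X\le e$. By Theorem B(1), $X$ then has pure dimension $e$, so $\dim\mathcal O_{X,x}=e-\delta(x)$ for all $x$. Also, $\mathbb F_\ell[e]$ automatically lies in ${}^pD^{\le0}(X)$. So, under their respective hypotheses on $S$, parts (2), (3) and (4) of Theorem B say that:

- $X$ is Cohen–Macaulay;
- $X$ is locally connected in codimension one;
- $\mathbb F_\ell[e]$ is perverse.

We now check that $\dim X\le e$ in each case.

*Very special level, including hyperspecial level.* Let $S$ be $K\pi^\mu K/K$ or its closure. Every class meeting $Y$ is at most $[\pi^\mu]$. This class has defect zero, and its Newton point is the Galois average of $\mu$. By (F5a),
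$$c\le\langle\rho,\mu-\nu_b\rangle+\tfrac12\operatorname{def}b.$$
Together with (F5b), this gives
$$e=\langle2\rho,\mu-\nu_b\rangle-c\ \ge\ d(\mu,b)\ \ge\ \dim X.$$
Hence $\dim X=e=d(\mu,b)$. The Schubert cell is perfectly smooth, which gives Theorem A(2). Taking its closure gives the first assertion of A(3), and gives A(1) by (F6).

For the last assertion of A(3), suppose that it fails in some connected component. Split the irreducible components of that connected component into two nonempty families, so that their unions $X_1,X_2$ satisfy $\dim(X_1\cap X_2)\le d-2$. These unions are closed, because the family of irreducible components is locally finite. They meet, by connectedness. At a generic point $x$ of $X_1\cap X_2$, the local ring of $X$ has dimension at least two and disconnected punctured spectrum. Then $U_x$ is disconnected, a contradiction.

*Cordial elements.* Let $S=IwI/I$, which is perfectly smooth. Every class meeting $Y$ is at most $[b_w]$. By (F5a) and cordiality,
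$$
\begin{aligned}
e&\ge\ell(w)-\langle\rho,\nu_{b_w}+\nu_b\rangle+\tfrac12(\operatorname{def}b_w-\operatorname{def}b)\\
&=\tfrac12\big(\ell(w)+\ell(\eta(w))-\operatorname{def}b-\langle2\rho,\nu_b\rangle\big).
\end{aligned}
$$
By (F5c), this is at least $\dim X_w(b)$. ∎

## 7. Siegel modular varieties

Let $\mathcal A_g$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$, with a full level structure of level at least $3$ and prime to $p$. For symmetric Newton polygons, write $\zeta\preceq\xi$ if $\zeta$ lies on or above $\xi$. Let $W_\xi\subset\mathcal A_g$ be the closed locus where the Newton polygon is $\preceq\xi$.

**Corollary 7.1.** *The local cohomology sheaves $\mathcal H^j_{W_\xi}(\mathcal O_{\mathcal A_g})$ vanish for $j\ne\operatorname{codim}W_\xi$. The perfection of $W_\xi$ is Cohen–Macaulay and locally connected in codimension one. In particular, this holds for the supersingular locus, for every $g$.*

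*Proof.* We quote two results. By Oort [Oo], $W_\xi$ has pure codimension equal to the length $c$ of a maximal chain $\xi=\xi_0\prec\dots\prec\xi_c$ ending at the ordinary polygon. By Li and Vasiu [LV], for an $F$-crystal on a locally noetherian $\mathbb F_p$-scheme, the locus where a given point is a break point of the Newton polygon is affine over the base.

Choose a break point $v$ of $\xi_i$ that is not on $\xi_{i-1}$, and let $v^*$ be its image under the symmetry. Let $\xi'$ be the lower convex hull of the lattice points on or above $\xi_i$ other than $v$ and $v^*$. It is a symmetric Newton polygon that misses $v$.

Every symmetric $\zeta\preceq\xi_i$ that misses $v$ satisfies $\zeta\preceq\xi'$. In particular $\xi_{i-1}\preceq\xi'\prec\xi_i$, so $\xi'=\xi_{i-1}$. A polygon $\zeta\preceq\xi_i$ that passes through $v$ has a break point there.

Thus $W_{\xi_i}\setminus W_{\xi_{i-1}}$ is the locus in $W_{\xi_i}$ where $v$ is a break point, and it is affine over $W_{\xi_i}$. Lemma 3.1 gives the vanishing for $j>c$. The vanishing for $j<c$ holds because $\mathcal A_g$ is smooth. The remaining assertions follow from Proposition 3.2(b) and (c), applied to the local rings of $\mathcal A_g$. ∎

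## 8. The perfection is necessary

We prove Proposition D. In this section $X$ denotes $X_{\le(1,0,-1)}(1)$ with its reduced structure in the usual affine Grassmannian of $\mathrm{GL}_3$. Its $k$-points are the lattices $L\subset k((\pi))^3$ such that $(L+\sigma L)/L$ has length at most one.

**Step 1. If $L\in X(k)$, then $L+\sigma L$ or $L\cap\sigma L$ is $\sigma$-stable.**

Suppose that neither is. Then $\pi(L+\sigma L+\sigma^2L)$ has colength one in $\sigma L$, while $L\cap\sigma L\cap\sigma^2L$ has colength two. So the first lattice is not contained in the second. Since $\pi\sigma^iL\subset\sigma^jL$ for $|i-j|\le1$, either $\pi\sigma^2L\not\subset L$ or $\pi L\not\subset\sigma^2L$. Replacing $\sigma$ by $\sigma^{-1}$ if necessary, assume the former.

Put $L_i=L+\dots+\sigma^iL$. Then $L_2/L$ is cyclic of length two. We show by induction that $L_i/L$ is cyclic of length $i$.

For $i\ge3$, the cyclic module $\sigma L_{i-1}/\sigma L$ has socle $\sigma L_1/\sigma L$. This differs from the simple module $L_1/\sigma L$, so $L_1\cap\sigma L_{i-1}=\sigma L$. Hence $L_i/L_1\cong\sigma L_{i-1}/\sigma L$ is cyclic of length $i-1$, with socle $L_2/L_1$. The socle of $L_i/L$ therefore lies in $L_2/L$, so it is simple. This completes the induction.

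But all $L_i$ lie in one $\sigma$-stable lattice, a contradiction.

**Step 2. A local description.**

By Step 1, $X$ is a locally finite union of projective planes, two for each $\sigma$-stable lattice $\Lambda$. One consists of the sublattices of colength one in $\Lambda$. The other consists of the lattices containing $\Lambda$ with colength one.

Let $\Lambda_0=k[[\pi]]^3$. The map $A\mapsto(1+\pi^{-1}A)\Lambda_0$ embeds the variety of square-zero $3\times3$ matrices in the big cell of the affine Grassmannian. Consider the linear planes
$$\{vw^T:w^Tv=0\},$$
where one of $v,w$ is a fixed nonzero $\mathbb F_q$-rational vector and the other varies. They map onto open neighbourhoods of $\Lambda_0$ in the projective planes through $\Lambda_0$.

Put $m=q^2+q+1$. Then $\mathcal O_{X,\Lambda_0}$ is the local ring at the vertex of the reduced cone over a curve $\Gamma\subset\mathbb P^8$ consisting of $2m$ lines. These lines meet in $m(q+1)$ points, one for each rational flag. Each such point lies on exactly two lines.

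**Step 3. A dimension count.**

Let $R$ be the homogeneous coordinate ring of $\Gamma$. If the cone were Cohen–Macaulay at its vertex, then $R_n=H^0(\Gamma,\mathcal O(n))$ for all $n$.

The space $R_n$ is a quotient of the part of bidegree $(n,n)$ of $k[v,w]/(w^Tv)$. Hence
$$\dim R_n\le\binom{n+2}2^2-\binom{n+1}2^2=(n+1)^3.$$
On the other hand, gluing sections on the lines at the nodes gives
$$h^0(\Gamma,\mathcal O(n))\ge2m(n+1)-m(q+1).$$
For $n=q-2$, the second bound exceeds the first by
$$m(q-3)-(q-1)^3=q^2-5q-2.$$
This is positive for $q\ge7$, so $X$ is not Cohen–Macaulay at $\Lambda_0$. ∎
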